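# Stability of discontinuous traveling waves of systems, uniformly in the viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that viscous approximations of a stable discontinuous traveling wave of a system of balance laws are nonlinearly stable, with a basin of attraction and an exponential decay rate independent of the viscosity. The shock may be large, the wave need not be piecewise constant, and the viscosity may be degenerate. We verify all hypotheses for the Saint-Venant equations with physical viscosity, for every discontinuous hydraulic shock below the inviscid instability threshold. This justifies the inviscid limit near these waves uniformly for all time.

## 1. Introduction

Consider
$$u_t+f(u)_x=g(u)+\varepsilon\,(B(u)u_x)_x,\qquad u(t,x)\in\mathbb R^n .\tag{1.1}$$
Suppose that for $\varepsilon=0$ there is a stable traveling wave containing a shock. Are its viscous approximations stable uniformly as $\varepsilon\to0$? Standard parabolic theory gives only a basin of attraction that shrinks with $\varepsilon$.

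The main physical example is the hydraulic shock of inclined shallow water flow. Yang and Zumbrun [YZ, §1.2] ask whether effects such as viscosity radically change its behavior at large amplitude, or whether the inviscid solutions remain accurate in the discontinuous regime.

**Previous results.**

- Blochas and Rodrigues [BR] proved uniform asymptotic stability for *scalar* equations with $B=1$ and piecewise constant waves, extending the inviscid result [DR]. Their proof uses the maximum principle. I know of no such theorem for systems.
- For $\varepsilon=0$, Faye and Rodrigues [FR] proved that spectrally stable Riemann shocks of systems are nonlinearly stable. Stability of inviscid hydraulic shocks is due to [YZ, SYZ] for Froude number $F<2$, and to [FRYZ] up to the sharp threshold in weighted spaces.
- For systems, the inviscid limit near a shock is known on bounded time intervals [GX, Ro, GMWZ]. The global results [BB, KV] concern small waves without source terms.
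- For detonations, Zumbrun [Z1] reduced small-viscosity *spectral* stability to that of the inviscid wave and of its shock layer. Viscous bores with linear friction are constructed in [ST, MT].

**New results.** Theorem A is a general uniform nonlinear stability theorem for systems. Theorem B applies it, with no unverified hypothesis, to hydraulic shocks of arbitrary amplitude. It answers the question of [YZ] for small viscosity and localized perturbations. Theorem C is the uniform viscous counterpart of the theorem of [FR].

Our data must be smoother, and better prepared inside the layer, than in the scalar theorem [BR]. We do not claim the sharp decay rate.

**Method.** The key idea comes from [BR]. One measures gradients against the two-scale weight $1+\varepsilon^{-1}e^{-\theta|x|/\varepsilon}$, uses parabolic linear theory only within $O(\varepsilon)$ of the shock, uses hyperbolic damping outside, and lets the phase act as a Rankine–Hugoniot shock position.

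Two new steps make this work for systems. A flux variable solves the linearized *inviscid* shock problem with a small source (Lemma 5). Moreover, at top order the layer is quasi-stationary, so it imposes the linearized Rankine–Hugoniot relation on the outer energy estimate (Lemma 6). We also use a localized phase condition as in [GMWZ, Z2], and Kawashima compensators as in [Ka, FR].

## 2. Statements

Fix a smooth weight $\Omega\ge1$ with $|\Omega^{(j)}|\le C_j\Omega$. The choice $\Omega=1$ is allowed. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2_\Omega=L^2(\Omega\,dx)$, and $H^j_\Omega$ for the associated Sobolev spaces.

The fast variable is $y=x/\varepsilon$. We use the same letter for a function of $x$ and of $y$. We write $|w|_L$ for the norm of $L^2((-L,L),dy)$ and $\operatorname{dist}_L$ for the associated distance.

**(H0) Structure.** The functions $f,g,B$ are smooth on an open set containing the closures of the ranges of $U_0$ and $V$ below. For some $0\le k<n$ and a constant matrix $Q$,
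$$u=(u^I,u^{II})\in\mathbb R^k\times\mathbb R^{n-k},\quad B=\operatorname{diag}(0,b(u)),\quad b+b^T>0,\quad f^I=Qu^{II},\quad g^I=0 .$$

**(H1) Inviscid wave.** $U_0(x-\sigma_0t)$ is a bounded weak solution for $\varepsilon=0$, with $U_0'\in H^\infty_\Omega(\mathbb R_\pm)$ and distinct traces $u_\pm=U_0(0^\pm)$. Put
$$A_0=f'(U_0)-\sigma_0,\qquad G_0=g'(U_0),\qquad A_\pm=A_0(0^\pm).$$
The eigenvalues of $A_0(x)$ are real and uniformly separated from each other and from $0$. There are $n-1$ outgoing modes, meaning negative eigenvalues of $A_-$ or positive eigenvalues of $A_+$.

**(H2) Symmetrizer.** For $x\neq0$ and $|u-U_0(x)|\le c$ there is a symmetric matrix $S(x,u)\ge c$, bounded together with its derivatives, such that $Sf'(u)$ is symmetric and $\xi\cdot SB(u)\xi\ge c|\xi^{II}|^2$. Put $S_0=S(x,U_0)$, $S_\pm=S_0(0^\pm)$ and
$$M_0=S_0G_0-S_0A_0'+(\Omega S_0A_0)'/(2\Omega).$$
We require:

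- (a) $r\cdot M_0(x)r\le-c|r|^2$ for every eigenvector $r$ of $A_0(x)$.
- (b) $w_+\cdot S_+A_+w_+-w_-\cdot S_-A_-w_-<0$ for every nonzero pair $(w_-,w_+)$ such that, for some scalar $m$,
$$A_+w_+-A_-w_-=m(u_+-u_-).\tag{2.1}$$

**(H3) Inviscid spectral stability.** Define
$$\mathcal Aw=-(A_0w)'+mU_0'+G_0w\qquad(x\ne0)$$
for those $w\in H^1_\Omega(\mathbb R\setminus\{0\})$ whose traces satisfy (2.1), which determines $m$. The operator $\mathcal A$ on $L^2_\Omega$ has no spectrum in $\operatorname{Re}\lambda\ge0$.

**(H4) Stable layer.** There is a solution of $B(V)V'=f(V)-f(u_\pm)-\sigma_0(V-u_\pm)$ that tends exponentially to $u_\pm$ as $y\to\pm\infty$. Put
$$B_*=B(V),\quad A_*w=(f'(V)-\sigma_0)w-(dB(V)w)V',\quad \mathcal Lw=(B_*w_y-A_*w)_y .$$
For every $L$,
$$\omega_L(t):=\sup_{\|z\|_{L^2(dy)}\le1}\operatorname{dist}_L(e^{t\mathcal L}z,\mathbb RV')\to0\qquad(t\to\infty).\tag{2.2}$$
If $k>0$, we also require that $\sigma_0\ne0$, and that $Qb(U_0)^{-1}A_0^{II,I}$ and $Qb(V)^{-1}A_*^{II,I}$ have uniformly positive symmetric parts.

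**(H5) Viscous waves.** For small $\varepsilon$, (1.1) has traveling waves $U_\varepsilon(x-\sigma_\varepsilon t)$ with $\sigma_\varepsilon\to\sigma_0$ and $U_\varepsilon(\varepsilon\,\cdot)\to V$ in $C^1_{loc}$. With $e_\varepsilon=e^{-\theta|x|/\varepsilon}$ for some $\theta>0$,
$$|\partial_x^j(U_\varepsilon-U_0)|\le C\varepsilon^{-j}e_\varepsilon+\vartheta_\varepsilon\quad(j=0,1),\qquad |\partial_x^jU_\varepsilon|\le C(1+\varepsilon^{-j}e_\varepsilon)\quad(j\le4)$$
for $x\neq0$, where $\vartheta_\varepsilon\to0$ in $L^\infty\cap L^2_\Omega$.

Condition (2.2) follows from the usual *Evans conditions*:

- (E1) $\mathcal L$ has no $L^2$ eigenvalue $\lambda\neq0$ with $\operatorname{Re}\lambda\ge0$.
- (E2) $V$ is a transversal connection.
- (E3) The outgoing eigenvectors and $u_+-u_-$ form a basis of $\mathbb R^n$.

**Known theorem ([ZH, MZ]).** *Let $V$ be the profile of a Lax shock with strictly hyperbolic noncharacteristic end states, either for $B=I$ or for isentropic Lagrangian gas dynamics. Under (E1)–(E3), for $t\ge1$, $e^{t\mathcal L}$ is the sum of an operator with range in $\mathbb RV'$, an operator of norm $O(t^{-1/4})$ from $L^2$ to $L^\infty$, and an operator of norm $O(e^{-ct})$ on $L^2$.*

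Fix $\phi\in C_c^\infty((-1,1);\mathbb R^n)$ with $\int\phi\cdot V'\,dy=1$, and put $\ell(w)=\int\phi\cdot w\,dy$. For a solution with datum $U_\varepsilon+v_0$, where $\ell(v_0)=0$, define $X,v,\mu$ by
$$v(t,x)=u(t,x+X(t))-U_\varepsilon(x),\quad \ell(v)=0,\quad X(0)=0,\quad \mu=X'-\sigma_\varepsilon .$$
The implicit function theorem determines $X$ as long as $\|v\|_\infty$ is small. Set
$$\rho=1+e_\varepsilon/\varepsilon,\qquad \|w\|_\rho=\|\rho^{1/2}w\|,\qquad \|w\|_*=\|\rho^{-1/2}w\|,$$
$$\mathcal E=\|v\|^2+\|v_t\|^2+\|v_{tt}\|^2+\|\varepsilon v^I_{ttx}\|^2,$$
$$N=\mathcal E^{1/2}+|\mu|+|\mu'|+\|v_x\|_*+\sup_x\big(|v|+|v_t|+|v_x|/\rho+\varepsilon|v_{tx}|\big).$$
Time derivatives at $t=0$ are computed from the equation.

**Theorem A.** *Assume (H0)–(H5). After decreasing $\theta$, there are $\varepsilon_0,\delta_0,\alpha,C>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$ and $v_0\in H^\infty_\Omega$.*

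*(i) If $\ell(v_0)=0$ and $N(0)\le\delta_0$, the solution is global and*
$$N(t)\le Ce^{-\alpha t}N(0).$$
*In particular, $X(t)-\sigma_\varepsilon t$ converges exponentially.*

*(ii) If $v_0=0$ on $[-\varepsilon,\varepsilon]$ and $\|v_0\|_{H^4_\Omega}\le\delta_0/C$, then $N(0)\le C\|v_0\|_{H^4_\Omega}$, so (i) applies.*

*(iii) Fix such a $v_0$ vanishing near $0$. As $\varepsilon\to0$, $\mu$ converges in $L^1(0,\infty)$, and $v$ converges uniformly on $[0,\infty)\times\mathcal K$ for every compact $\mathcal K\not\ni0$. The limit describes the single-shock inviscid solution with datum $U_0+v_0$.*

The viscous Saint-Venant equations are
$$h_t+(hu)_x=0,\qquad (hu)_t+\Big(hu^2+\frac{h^2}{2F^2}\Big)_x=h-|u|u+\varepsilon(hu_x)_x .$$
In mass coordinates, with $\tau=1/h$ and velocity $u>0$, they read
$$\tau_t-u_x=0,\qquad u_t+p(\tau)_x=1-\tau u^2+\varepsilon(\tau^{-2}u_x)_x,\qquad p=\frac1{2F^2\tau^2}.\tag{2.3}$$
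Let $\nu^2>1$ be the ratio of the limiting heights. By [FRYZ], discontinuous noncharacteristic hydraulic shocks exist exactly when $(\nu+1)/\nu^2<F<\nu(\nu+1)$. They are unstable, even in weighted spaces, when $F>\sqrt{2\nu(\nu+1)}$.

**Theorem B.** *Let $\nu>1$ and*
$$\frac{\nu+1}{\nu^2}<F<\sqrt{2\nu(\nu+1)}.\tag{2.4}$$
*Then the hydraulic shock of (2.3) satisfies (H0)–(H5), with an exponential weight $\Omega$ and with $\sigma_\varepsilon=\sigma_0$. Thus viscous hydraulic shocks exist for small $\varepsilon$ and satisfy all conclusions of Theorem A.*

**Theorem C.** *Let $B=I$ and $\Omega=1$. Let $U_0$ be a piecewise constant shock with strictly hyperbolic noncharacteristic end states. Assume the hypothesis of [FR]: the spectrum of the linearized free boundary problem lies in $\{\operatorname{Re}\lambda<-\alpha_0\}\cup\{0\}$ for some $\alpha_0>0$, and $0$ is simple. Assume that the shock has a layer satisfying (E1)–(E3). Then viscous waves as in (H5) exist and satisfy all conclusions of Theorem A.*

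## 3. Preliminaries independent of the viscosity

Let $r_j(x)$ be unit eigenvectors of $A_0$, with eigenvalues $\lambda_j$. Define a skew matrix $K(x)$ by
$$r_i\cdot Kr_j=\frac{r_i\cdot(M_0+M_0^T)r_j}{\lambda_i^{-1}-\lambda_j^{-1}}\qquad(i\ne j).$$
Then $K$ and $K'$ are bounded on each half-line. The quadratic form of $M_0+KA_0^{-1}$ is diagonal in the basis $(r_j)$, so (H2a) gives
$$\xi\cdot(M_0+KA_0^{-1})\xi\le-c|\xi|^2.\tag{3.1}$$

**Lemma 1.** *$\mathcal A$ generates an exponentially stable semigroup on $L^2_\Omega$.*

*Proof.* Let $|w_\partial|^2=|w(0^-)|^2+|w(0^+)|^2$. Then $|m|\le C|w_\partial|$, and (H2b) gives
$$\operatorname{Re}\langle S_0\mathcal Aw,w\rangle\le\operatorname{Re}\langle M_0w+mS_0U_0',w\rangle-c|w_\partial|^2.\tag{3.2}$$
Thus $\mathcal A$ is quasi-dissipative. By (H2b) and the count in (H1), relation (2.1) determines $m$ and the outgoing traces from the incoming ones. For large real $\lambda$, the resolvent equation without lower order terms is therefore solvable along characteristics. The method of continuity restores those terms. By the Lumer–Phillips theorem, $\mathcal A$ is a generator.

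Let $(\lambda-\mathcal A)w=h$ with $\operatorname{Re}\lambda\ge0$ and $|\lambda|$ large. Put $Y=\|w\|^2+|w_\partial|^2+\|h\|^2$. Then $\lambda A_0^{-1}w=-w'+O(Y^{1/2})$ in $L^2_\Omega$. Integration by parts gives $\operatorname{Im}\langle Kw',w\rangle=O(Y)$ and $\langle S_0U_0',w\rangle=O(Y^{1/2}/|\lambda|)$. Hence
$$|\operatorname{Re}\langle KA_0^{-1}w,w\rangle|\le C(\operatorname{Re}\lambda\,\|w\|^2+Y)/|\lambda|.$$
Now (3.1) and (3.2) give $\|w\|\le C\|h\|$. With (H3), the resolvent is bounded on $\operatorname{Re}\lambda\ge0$. The Gearhart–Prüss theorem concludes the proof. ∎

For a block matrix $A$, put
$$P(A,b)=b^{-1}\big(A^{II,II}-A^{II,I}(A^{I,I})^{-1}A^{I,II}\big).$$
This is the matrix obtained by eliminating $z^I$ from $Bz'=Az$.

The matrices $P_0(x)=P(A_0,b(U_0))$ have no imaginary eigenvalue. Indeed, suppose $A_0z=i\xi Bz$ with $\xi$ real. The imaginary part of the product with $S_0\bar z$ gives $\xi z^{II}=0$, so $A_0z=0$ and $z=0$. The same argument applies to limit points of $(A_0,B(U_0),S_0)$. Thus $P_0$ is hyperbolic uniformly in $x$.

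Let $\mathcal Z=\{Z:\mathcal LZ\in\mathbb RV',\ \ell(Z)=0\}$, and let $\mathcal Z_b$ be its subspace of bounded functions.

**Lemma 2.** *$\mathcal Z$ is finite dimensional. Each $Z\in\mathcal Z_b$ has limits $Z_\pm$ satisfying (2.1), and*
$$|Z(y)-Z_\pm|\le Ce^{-c|y|}|Z|_1\quad(\pm y\ge0),\qquad |Z|_1\le C(|Z_-|+|Z_+|).$$
*For $Z\in\mathcal Z$ and $L\ge1$, we have $\operatorname{dist}_1(Z,\mathcal Z_b)\le Ce^{-cL}|Z|_L$.*

*Proof.* Integration gives $B_*Z'=A_*Z-mV-q$ with constants $m,q$. Eliminating $Z^I$ gives a linear ODE whose matrix and source converge exponentially. The limiting matrices $P_0(0^\pm)$ are hyperbolic.

On each half-line, $Z$ is therefore the sum of an exponentially convergent solution and an exponentially growing homogeneous solution, both depending linearly on $Z$. The space $\mathcal Z_b$ is the common kernel of the two growing parts. This proves the first and last bounds. The identities $A_\pm Z_\pm=mu_\pm+q$ give (2.1).

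If $Z_\pm=0$, then $m=0$ and $q=0$, so $Z\in L^2$ and $e^{t\mathcal L}Z=Z$. By (2.2), $Z\in\mathbb RV'$, and $\ell(Z)=0$ forces $Z=0$. This injectivity proves the remaining bound. ∎

## 4. Estimates at fixed time

In Sections 4 and 5 we consider a smooth solution with $N\le\delta$ on $[0,T]$. Constants are independent of $\delta,\varepsilon,T$. The symbol $o$ denotes a bound that tends to $0$ as $(\delta,\varepsilon)\to0$ with all other parameters fixed.

Write $u=U_\varepsilon+v$ for the solution in the moving frame, and $s=\sigma_\varepsilon+\mu$. Put
$$\mathcal D(w)=\|w\|^2+|w|_1^2+\varepsilon\|w_x\|^2,\qquad \mathbf D=\mathcal D(v)+\mathcal D(v_t)+\mathcal D(v_{tt})\ge\mathcal E .$$
We often use $\varepsilon\rho\le2$. Since $|w(y)|^2\le C(1+|y|)\mathcal D(w)$, we have
$$\|w\|_\rho^2\le C\mathcal D(w),\qquad \int_{|y|\ge L}\frac{e_\varepsilon}{\varepsilon}|w|^2\,\Omega\,dx\le Ce^{-\theta L/2}\mathcal D(w).\tag{4.1}$$

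Each of the pairs $(w,m)=(v,\mu),\ (v_t,\mu'),\ (v_{tt},\mu'')$ solves
$$w_t+(Aw-\varepsilon Bw_x-mW)_x=Gw+\mathcal F,\qquad \ell(w)=0,\tag{4.2}$$
with $B=B(u)$. For the last two pairs,
$$Aw=(f'(u)-s)w-\varepsilon(dB(u)w)u_x,\qquad G=g'(u),\qquad W=u.$$
For the first pair, replace $f',dB,g'$ by their averages over the segment $[U_\varepsilon,u]$, and replace $u_x,W$ by $U_\varepsilon',U_\varepsilon$.

For the first two pairs $\mathcal F=0$. For the third, with $z=v_t$,
$$\mathcal F=d^2g(z,z)+\big(2\mu'z-d^2f(z,z)+2\varepsilon(dB\,z)z_x+\varepsilon\, d^2B(z,z)u_x\big)_x.\tag{4.3}$$

The equation for $u$ gives
$$\varepsilon|u^{II}_{xx}|\le C(|u_t|+|u_x|+|g(u)|)\le C\rho.\tag{4.4}$$
Together with (H5) and $N\le\delta$, this yields in all three cases
$$\begin{gathered}|A-A_0|+|G-G_0|\le o+Ce_\varepsilon,\qquad |A_x|+|B_x|+|W_x|\le C\rho,\qquad \|W_x\|_*\le C,\\ |A_t|+|B_t|+\|W-U_0\|+\|W_t\|\le o,\\ |A-A_*|+|B-B_*|+|W_y-V'|\le o\quad\text{on bounded }y\text{-intervals}.\end{gathered}\tag{4.5}$$

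Apply $\varepsilon\ell$ to (4.2) and move all derivatives off $w$ by integration by parts. Since $\ell(W_y)=1+o$,
$$|m|\le C|w|_1+C\|\mathcal F\|_*.\tag{4.6}$$

**Lemma 3.** *Let $w=v$ or $w=v_t$. Then*
$$\|w_x\|_*+\varepsilon\|w^{II}_{xx}\|_*\le C(\|w_t\|+\|w\|_\rho).\tag{4.7}$$
*For each $\eta>0$, if $\delta,\varepsilon$ are small enough,*
$$\mathcal D(w)\le\eta\|w_t\|^2+C_\eta\|w\|^2.\tag{4.8}$$
*Moreover $N\le C\mathcal E^{1/2}$.*

*Proof.* Write (4.2) as $(A-\varepsilon B_x)w_x-\varepsilon Bw_{xx}=h$, where
$$|h|\le C(|w_t|+\rho|w|+|m||W_x|).$$
Its two blocks give
$$sw^I_x=Qw_x^{II}+w_t^I-mW_x^I,\qquad \partial_yw_x^{II}=P(A-\varepsilon B_x,b)\,w_x^{II}+O(|h|).\tag{4.9}$$
The last matrix differs by $o+O(e^{-\theta|y|})$ from $P_0(\varepsilon y)$, which is uniformly hyperbolic and slowly varying. By the slow variation and roughness theorems [Co, Lectures 4 and 6], it has exponential dichotomies on both half-lines, with uniform constants. The exponent $\theta_0$ depends only on $P_0$. We fix $\theta\le\theta_0/2$.

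Interpolation on $|y|\le1$ gives $|w_x^{II}(0)|\le C\varepsilon^{-1}|w|_1+C\int_{-1}^1|h|\,dy$. Therefore
$$|w_x^{II}|\le C\varepsilon^{-1}e_\varepsilon|w|_1+C\gamma_\varepsilon*|h|,\qquad\gamma_\varepsilon=\varepsilon^{-1}e^{-\theta_0|x|/\varepsilon}.\tag{4.10}$$
Since $\rho(x)\le\rho(x')e^{\theta|x-x'|/\varepsilon}$, convolution with $\gamma_\varepsilon$ is uniformly bounded for $\|\cdot\|_*$, and $\gamma_\varepsilon*\rho\le C\rho$. Now (4.6), (4.9) and (4.10) prove (4.7).

Suppose (4.8) fails. Then there is a sequence with $\delta,\varepsilon\to0$ along which, after normalizing $(w,m)$,
$$\mathcal D(w)=1,\qquad \|w_t\|^2\le1/\eta,\qquad\|w\|\to0.$$
By (4.7), $\|w_x\|_*$ is bounded. Integrating $(|w|^2)_x$ from infinity and using (4.1) gives
$$|w(y)|^2\le C_\eta(\|w\|+e^{-\theta|y|/4}).$$
The sequence is bounded in $H^1_{loc}(dy)$, and $m$ is bounded. By (4.2) and (4.5), every locally uniform limit belongs to $\mathcal Z$. It decays at both ends, so it vanishes by Lemma 2.

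Hence $\|w\|_\rho\to0$ by (4.1), and $m\to0$. Integration by parts and (4.7) give $\varepsilon\|w_x^{II}\|^2\le C_\eta\|w\|_\rho\to0$. Then (4.9) gives $\varepsilon\|w_x^I\|^2\to0$. This contradicts $\mathcal D(w)=1$.

It follows that $\|w\|_\rho+\|w_x\|_*+|m|\le C\mathcal E^{1/2}$ for both pairs. Also $\|w\|_\infty^2\le2\|w\|_\rho\|w_x\|_*$. Finally, (4.9) and (4.10) give $|v_x|\le C\rho\,\mathcal E^{1/2}$ and
$$\varepsilon|v_{tx}|\le C\big(\|v_t\|_\infty+|\mu'|+\sqrt\varepsilon\|v_{tt}\|+\varepsilon\|v_{tt}^I\|_\infty\big)\le C\mathcal E^{1/2}.\qquad∎$$

By (4.3) and (4.4), $|\mathcal F|\le C\delta(\rho|z|+|z_x|+\varepsilon|z^{II}_{xx}|)$. The first blocks satisfy
$$\mathcal F^I=2\mu'z^I_x,\qquad su^I_{xx}=z^I_x+Qu^{II}_{xx},\qquad sz^I_{xx}=v^I_{ttx}+Qz^{II}_{xx}-\mu'u^I_{xx}.$$
Since $g(U_0)=A_0U_0'\in L^2_\Omega$, Lemma 3 and (4.4) give
$$\|u_x\|_*+\varepsilon\|u_{xx}\|_*\le C,\qquad \|\mathcal F\|_*+\varepsilon\|\mathcal F^I_x\|_*\le o\,\mathcal E^{1/2}.\tag{4.11}$$

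## 5. The space-time estimate

Put $\mathcal I=\int_0^T\mathbf D\,dt$. Call a quantity *negligible* if, for every $\eta>0$, it is at most $\eta\mathcal I+C_\eta\mathcal E(0)$ once $\delta,\varepsilon$ are small enough depending on $\eta$. We shall prove that $\mathcal I\le C\mathcal E(0)$.

Fix a smooth even function $0\le\chi_1\le1$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Put $\chi_L=\chi_1(y/L)$. Fix $L_0$ so that $S=S(x,u)$ is defined for $|y|\ge L_0$. For the last two pairs in (4.2), write
$$A=\hat A+\check A,\qquad \hat A=f'(u)-s,\qquad|\check A|\le C\varepsilon\rho .$$

**Lemma 4 (rough energy estimate).** *For $w=v_{tt}$ there is a functional $E_0\simeq\|w\|^2+\|\varepsilon w_x^I\|^2$ such that*
$$E_0'+c\varepsilon\|w_x\|^2\le C\|w\|_\rho^2+o\,\mathbf D.\tag{5.1}$$

*Proof.* Write $w_t+Aw_x-\varepsilon(Bw_x)_x=h$. Here $h^I=mu_x^I+\mathcal F^I$, so (4.5), (4.6) and (4.11) give
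$$\|h\|_*+\varepsilon\|h^I_x\|_*\le C\|w\|_\rho+o\,\mathbf D^{1/2}.$$
Let $\bar S=\chi_{L_0}S+(1-\chi_{L_0})I$. Then $\bar SA$ equals the symmetric matrix $\chi_{L_0}S\hat A$ plus $O(\varepsilon\rho)$. Hence
$$\tfrac12\tfrac d{dt}\langle\bar Sw,w\rangle+c\varepsilon\|w_x^{II}\|^2\le C\|w\|_\rho\big(\|w\|_\rho+\|h\|_*+\sqrt\varepsilon\|w_x\|\big).\tag{5.2}$$
If $k=0$, this proves the lemma.

If $k>0$, put $D=\partial_t-s\partial_x$, $\zeta=\varepsilon w^I_x$, $\beta=Qb^{-1}$ and $J=\frac12\|\zeta\|^2+\langle\zeta,\beta w^{II}\rangle$. The equations give
$$D\zeta=\varepsilon(h^I-Qw^{II}_x)_x,\qquad D\zeta+\beta Dw^{II}=-\beta A^{II,I}w_x^I+O(|w_x^{II}|+|h|+\varepsilon|h_x^I|).$$
By (H4) and (4.5), the symmetric part of $\beta A^{II,I}$ is uniformly positive. We have
$$J'=\langle\zeta,D\zeta+\beta Dw^{II}\rangle+\langle D\zeta,\beta w^{II}\rangle+\langle\zeta,(D\beta)w^{II}\rangle+O(\|\zeta\|^2+\|w\|^2).$$
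Integrate the second term by parts and use $|\beta_x|+|D\beta|\le C\rho$. This gives
$$J'+c\varepsilon\|w_x^I\|^2\le C\varepsilon\|w_x^{II}\|^2+C\|w\|_\rho^2+o\,\mathbf D .$$
Adding a small multiple of this inequality to (5.2) proves the lemma. ∎

Integrating (5.1) and the derivatives of $\|v\|^2$ and $\|v_t\|^2$, we get
$$\sup_{[0,T]}\mathcal E\le C(\mathcal E(0)+\mathcal I).\tag{5.3}$$

**Lemma 5 (lower order terms).** *For $w=v$ and $w=v_t$, both $\int_0^T\mathcal D(w)\,dt$ and $\sup_{[0,T]}\mathcal D(w)$ are negligible.*

*Proof.* Define $\tilde w$ by equating the inviscid and viscous fluxes:
$$A_0\tilde w-mU_0=Aw-\varepsilon Bw_x-mW .$$
The right side is continuous at $0$. Thus $\tilde w$ satisfies (2.1) exactly, and (4.2) becomes
$$\tilde w_t-\mathcal A\tilde w=(\tilde w-w)_t+Gw-G_0\tilde w.\tag{5.4}$$
Here
$$\tilde w-w=A_0^{-1}\big((A-A_0)w-\varepsilon Bw_x-m(W-U_0)\big).$$
Use (4.5), (4.6), (4.11) and $\|e_\varepsilon w\|\le\sqrt\varepsilon\|w\|_\rho$, for both $w$ and $w_t$. They show that $\|\tilde w-w\|\le o\,\mathcal D(w)^{1/2}$, and that the right side of (5.4) has norm at most $o\,\mathbf D^{1/2}$.

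Lemma 1 and Duhamel's formula give $\int_0^T\|w\|^2dt\le C\mathcal E(0)+o\,\mathcal I$. The first claim now follows from (4.8). The second follows from $|\frac d{dt}\mathcal D(w)|\le2\mathcal D(w)^{1/2}\mathbf D^{1/2}$. ∎

For the rest of this section, $w=v_{tt}$, $z=v_t$ and $m=\mu''$. By (5.1), (4.1) and Lemma 5, there is a fixed $L_1\geq1$ such that
$$\mathcal I\le C\int_0^T(\|w\|^2+|w|_{L_1}^2)\,dt+\text{negligible}.\tag{5.5}$$

**Lemma 6 (the layer is quasi-stationary).** *For every $L\ge1$, $\int_0^T\operatorname{dist}_L(w,\mathcal Z_b)^2\,dt$ is negligible.*

*Proof.* In the fast time $\hat t=t/\varepsilon$, equation (4.2) reads
$$w_{\hat t}=\mathcal Lw+mV'+\Phi_0+(0,\Phi_1)_y,$$
where
$$\Phi_0=((s-\sigma_0)w_y^I,0)+m(u_y-V')+\varepsilon(Gw+\mathcal F),\qquad \Phi_1=\big((B-B_*)w_y-(A-A_*)w\big)^{II}.$$
Let $\|h\|_\flat=\|h/\cosh y\|_{L^2(dy)}$. The coefficient differences are bounded, and they tend to zero locally uniformly. With (4.6) and (4.11), this gives
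$$\|\Phi_0\|_\flat+\|\Phi_1\|_\flat\le o\,\mathbf D^{1/2}.\tag{5.6}$$

Any solution of $h_{\hat t}=\mathcal Lh+\Psi_0+(0,\Psi_1)_y$ satisfies
$$\tfrac d{d\hat t}\|h\|_\flat^2\le C(\|h\|_\flat^2+\|\Psi_0\|_\flat^2+\|\Psi_1\|_\flat^2),\tag{5.7}$$
and the same holds in $L^2(dy)$. Indeed, in the energy identity $h^I\cdot h^I_y$ is an exact derivative. Every other derivative can be placed on $h^{II}$ and absorbed by the diffusion.

Fix $L'\ge L$ and $T_0\ge1$. For $\hat t\ge T_0$, put $w_0=w(\hat t-T_0)$. Since $\mathcal LV'=0$, (5.6) and (5.7) give
$$\operatorname{dist}_{L'}\big(w(\hat t)-e^{T_0\mathcal L}w_0,\ \mathbb RV'\big)^2\le o\int_{\hat t-T_0}^{\hat t}\mathbf D\,d\hat t' .\tag{5.8}$$

The function $h(\xi)=(e^{\xi\mathcal L}-1)w_0$ solves $h_\xi=\mathcal Lh+\mathcal Lw_0$ with $h(0)=0$. Because $A_*'$ decays exponentially, both $(A_*w_0)_y$ and $B_*\partial_yw_0$ have $L^2(dy)$ norm at most $C\mathcal D(w_0)^{1/2}$. The unweighted form of (5.7) gives
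$$\|h(\xi)\|_{L^2(dy)}\le C\mathcal D(w_0)^{1/2}\qquad(0\le\xi\le1).$$

Put $\bar w=\int_0^1e^{(T_0+\xi)\mathcal L}w_0\,d\xi$. Then
$$\mathcal L\bar w=e^{T_0\mathcal L}h(1),\qquad\bar w-e^{T_0\mathcal L}w_0=e^{T_0\mathcal L}\int_0^1h(\xi)\,d\xi .$$
By (2.2), both functions are within $C\omega_{L'}(T_0)\mathcal D(w_0)^{1/2}$ of $\mathbb RV'$ in $|\cdot|_{L'}$.

Write $\mathcal L\bar w=c_0V'+R$ with $R$ of this size. Solve $B_*q'-A_*q=\int_0^yR$ with $q^{II}(0)=0$. Then $|q|_{L'}\le C_{L'}|R|_{L'}$. On $[-L',L']$, the function $\bar w-q$ agrees with an element of $\mathcal Z\oplus\mathbb RV'$. Since $\ell(w)=0$, we may apply the projection $h\mapsto h-\ell(h)V'$ to the resulting approximation of $w$. With (5.8), we obtain
$$\operatorname{dist}_{L'}(w(\hat t),\mathcal Z)^2\le C_{L'}\,\omega_{L'}(T_0)^2\,\mathbf D(\hat t-T_0)+o\int_{\hat t-T_0}^{\hat t}\mathbf D\,d\hat t'.$$
Lemma 2 and $|w|_{L'}\le CL'\mathbf D^{1/2}$ give
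$$\operatorname{dist}_L(w,\mathcal Z_b)\le\operatorname{dist}_{L'}(w,\mathcal Z)+C_LL'e^{-cL'}\mathbf D^{1/2}.$$
Given $\eta$, choose $L'$ large, then $T_0$ large, then $\delta,\varepsilon$ small. The integral over $t\ge\varepsilon T_0$ is then at most $\eta\mathcal I$.

For $t\le\varepsilon T_0$, (5.1) gives $E_0'\le C\varepsilon^{-1}E_0+o\,\mathbf D$. Hence $\|w\|^2\le C_{T_0}\mathcal E(0)+o\,\mathcal I$ there. Since $|w|_L^2\le\|w\|^2/\varepsilon$, this interval contributes at most $C_{T_0}\mathcal E(0)+o\,\mathcal I$. ∎

**Proposition 7.** *For small $\delta,\varepsilon$, we have $\sup_{[0,T]}\mathcal E+\mathcal I\le C\mathcal E(0)$.*

*Proof.* Take $L\ge\max(L_0,L_1)$ large and put $\chi=\chi_L$. In this proof $c$ and $C$ do not depend on $L$. Choose $Z(t)\in\mathcal Z_b$ minimizing $\Delta=|w-Z|_{2L}$. Call a term an *error* if it is bounded by
$$(CL^{-1/2}+o)\,\mathbf D+C\Delta^2+C_L\,\mathcal D(z)^{1/2}\mathbf D^{1/2}.$$
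With $M=SG-S\hat A_x+(\Omega S\hat A)_x/(2\Omega)$, we have
$$\begin{aligned}\tfrac12\tfrac d{dt}\langle\chi Sw,w\rangle={}&\tfrac12\langle\chi_xS\hat Aw,w\rangle+\langle\chi Sw,(\varepsilon Bw_x-\check Aw)_x\rangle+m\langle\chi Sw,u_x\rangle+\langle\chi Mw,w\rangle\\&+\langle\chi Sw,\mathcal F\rangle+\tfrac12\langle\chi S_tw,w\rangle .\end{aligned}$$
The second line is at most $o\,\mathbf D$. We treat the other four terms in order.

*Flux through the layer.* The function $\chi_y$ is $O(1/L)$, is supported in $L\le|y|\le2L$, and has integral $\pm1$ on $\pm y>0$. On its support,
$$\Omega S\hat A=\Omega(0)S_\pm A_\pm+o+O(e^{-\theta L}),\qquad Z=Z_\pm+O(e^{-cL}|Z|_1).$$
By Lemma 2 and (H2b), for large $L$ the term is at most
$$-c|Z|_1^2+C\Delta^2\le-c|w|_{L_1}^2+C\Delta^2 .$$

*Viscous term.* Integrate by parts and discard $-\varepsilon\langle\chi Sw_x,Bw_x\rangle\le0$. The terms without $\chi_x$ are bounded by
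$$C\int_{|y|\ge L}\varepsilon\rho\,|w|\,(|w_x|+\rho|w|)\,\Omega\,dx\le C(\varepsilon+e^{-\theta L})^{1/2}\,\mathbf D.$$
Those with $\chi_x$ are bounded by $CL^{-1}(|w|_{2L}\mathbf D^{1/2}+\mathbf D)$. Since $|w|_{2L}\le C\sqrt L\,(|w|_1+\Delta)$, all of these are errors.

*Phase term.* We have $|m|\le C\mathbf D^{1/2}$. By (H5) and $N\le\delta$,
$$\|\chi(Su_x-S_0U_0')\|_*\le o+Ce^{-\theta L/2}.$$
So, up to an error, the term equals $m\langle\chi S_0U_0',w\rangle$. Substitute
$$w=(\varepsilon Bz_x-Az)_x+\mu'u_x+Gz\tag{5.9}$$
and integrate by parts. Since $\|\chi S_0U_0'\|_\rho+\|(\chi S_0U_0')_x\|_*\le C_L$, the inner product is at most $C_L\mathcal D(z)^{1/2}$. Thus the phase term is an error.

*Damping term.* On the support of $\chi$ we have $|M-M_0|\le o+Ce_\varepsilon/\varepsilon$. Also $\langle(1-\chi)w,w\rangle\le o\,\mathbf D$. By (4.1) and (3.1), the term is at most
$$-c\|w\|^2-\langle\chi KA_0^{-1}w,w\rangle+\text{error}.$$
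By (5.9),
$$-A_0^{-1}w=z_x+A_0^{-1}\big((A-A_0)z_x-\varepsilon(Bz_x)_x+(A_x-G)z-\mu'u_x\big).$$
The term $(A-A_0)z_x$ contributes at most $(o+Ce^{-\theta L})\|z_x\|_*\|w\|_\rho$, which is an error by (4.7). The remaining terms in the parentheses contribute at most $C_L\mathcal D(z)^{1/2}\mathbf D^{1/2}$, after one integration by parts in the viscous term. Here we used $|\chi_x|\le C_L\rho$. Finally, $K$ is skew and $w=z_t$, so
$$\langle\chi Kz_x,w\rangle=\tfrac12\tfrac d{dt}\langle\chi Kz_x,z\rangle+O(C_L\|z\|_\rho\|w\|_\rho).$$

*Conclusion.* We have proved
$$\tfrac12\tfrac d{dt}\big(\langle\chi Sw,w\rangle-\langle\chi Kz_x,z\rangle\big)+c(\|w\|^2+|w|_{L_1}^2)\le\text{error}.$$
The quantity $|\langle\chi Kz_x,z\rangle|\le C\mathcal E^{1/2}\mathcal D(z)^{1/2}$ is negligible by (5.3) and Lemma 5. Integrate in time and use Lemmas 5 and 6 together with (5.5). This gives
$$\mathcal I\le CL^{-1/2}\mathcal I+\text{negligible}.$$
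Fix $L$ large and then take $\delta,\varepsilon$ small. We obtain $\mathcal I\le C\mathcal E(0)$, and (5.3) finishes the proof. ∎

## 6. Proof of Theorem A

**(i)** For fixed $\varepsilon$, the standard local theory for hyperbolic–parabolic systems [Ka] gives a solution with $v\in H^\infty_\Omega$. By the usual tame energy estimates, it continues as long as it stays Lipschitz and in a compact subset of the state domain.

While $N\le\delta$, Lemma 3 and Proposition 7 give $N(t)\le CN(0)$. If $\delta_0$ is small, a continuity argument shows that the solution is global with $N\le\delta$. Proposition 7 then applies on every interval:
$$\mathcal E(t_2)+\int_{t_1}^{t_2}\mathcal E\,dt\le C\mathcal E(t_1).$$
Hence $(t_2-t_1)\mathcal E(t_2)\le C^2\mathcal E(t_1)$. So $\mathcal E$ is at least halved over each interval of length $2C^2$, which proves (i).

**(ii)** On $[-\varepsilon,\varepsilon]$ at time $0$ we have $v_t=\mu U_\varepsilon'$, so $\ell(v_t)=0$ forces $\mu(0)=0$. Then $v_{tt}=\mu'U_\varepsilon'$ there, so $\mu'(0)=0$.

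Each function occurring in $N(0)$ is now a sum of terms
$$\varepsilon^a\,\Psi\prod\partial_x^{i_p}U_\varepsilon\prod\partial_x^{j_q}v_0 .$$
Here $\Psi$ is bounded and there is at least one factor involving $v_0$. The total orders $i=\sum i_p$ and $j=\sum j_q$ satisfy $i+j\le\min(a+2,4)$. For the supremum norms, $i+j\le3$.

By (H5), the first product is $O(1+\varepsilon^{-i}e_\varepsilon)$. Its bounded part contributes $O(\|v_0\|_{H^4_\Omega})$. If $i\ge1$, then $j\le3$, and Taylor's formula gives $|\partial_x^{j_q}v_0|\le C|x|^{3-j_q}\|v_0\|_{H^4_\Omega}$. The singular part is therefore bounded pointwise by $C\varepsilon\,e_\varepsilon^{1/2}\|v_0\|_{H^4_\Omega}$. This proves (ii).

**(iii)** By (i) and the Arzelà–Ascoli theorem, subsequences of $(v,\mu)$ converge locally uniformly away from $x=0$. Any limit $v$ is small and Lipschitz on each side, with $v,v_t,v_x\in L^\infty_tL^2_\Omega$ there. Since $\varepsilon|u_x|\le C\varepsilon\rho\to0$ in $L^1_{loc}$, the limit is a weak solution of the inviscid system in the moving frame.

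Let $(w,m)$ be the difference of two such limits $(u,\mu)$ and $(\tilde u,\tilde\mu)$. Then
$$w_t+(f'(u)-\sigma_0-\mu)w_x=O(|w|)+m\tilde u_x ,$$
and (2.1) holds up to $O(\delta)(|w_\partial|+|m|)$. Thus $|m|\le C|w_\partial|$, and (H2b) gives $\frac d{dt}\langle S(x,u)w,w\rangle\le C\|w\|^2$. Hence $w=0$ and $m=0$, so the whole family converges. The uniform exponential decay in (i) extends the convergence to $t\in[0,\infty)$. ∎

## 7. Proof of Theorem B

In this section $u$ is the scalar velocity. Hypothesis (H0) holds with $k=1$, $Q=-1$ and $b=\tau^{-2}$.

### The wave (H1)

By scaling, take the right state to be $(1,1)$ and the left state to be $(\tau_L,\nu)$, with $\tau_L=\nu^{-2}$. The speed is $s=\nu^2/(\nu+1)$, and all profiles satisfy $u=1+s(1-\tau)$. Put
$$a^2=-p'=F^{-2}\tau^{-3},\quad d=a^2-s^2,\quad \Pi=p+s^2\tau,\quad R=1-\tau u^2 .$$
The cubic $R$ has the simple roots $\tau_L<1<(\nu+1)^2/\nu^2$, and $R_\tau(\tau_L)<0$.

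Condition (2.4) gives $d(1)<0<d(\tau_L)$. The function $\Pi$ is strictly convex with $\Pi_\tau=-d$. So there is a unique $\tau_*<1$ with $\Pi(\tau_*)=\Pi(1)$. It satisfies
$$d(\tau_*)>0,\qquad F^2s^2=\frac{1+\tau_*}{2\tau_*^2}.\tag{7.1}$$

The wave is $\tau=1$ for $x>0$. For $x<0$ it solves $\tau'=-R/d$ with $\tau(0^-)=\tau_*$, and it tends to $\tau_L$ at the rate $\eta_L=-R_\tau(\tau_L)/d(\tau_L)$. The eigenvalues of $A_0$ are $\pm a-s$, with eigenvectors $r_\pm=(1,\mp a)$.

Take $\Omega=e^{\eta_L|x|}$ for $x\le-1$ and $\Omega=e^{\eta_Rx}$ for $x\ge1$, with $\eta_R$ large. Then (H1) holds.

**Lemma 8.** *On $x<0$, the functions $\kappa=2\tau ua^2-su^2$ and $\Gamma=\kappa+\frac s2(a^2)_x$ are uniformly positive.*

*Proof.* Both are continuous functions of $\tau$ on the closed interval between $\tau_L$ and $\tau_*$. So it suffices to prove positivity there.

Suppose $\tau_*\le\tau_L$. Then $(a^2)_x\ge0$, so $\Gamma\ge\kappa$. The function $u\tau^2$ increases on $(0,\tau_L]$. Hence $F^2su\tau^2\le F^2/(\nu(\nu+1))<2$, which says that $\kappa>0$.

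Suppose $\tau_*>\tau_L$. Then $R\le0$ and $\kappa\ge\Gamma$. With $\mathcal M=s^2/a^2$,
$$\frac\Gamma s=\frac{2\tau us}{\mathcal M}-u^2+\frac{3R}{2\tau(1-\mathcal M)}.$$
The right side decreases in $\mathcal M\in(0,1)$. By (7.1) and $\tau\le\tau_*$, we have $\mathcal M\le\tau(1+\tau)/2$. Substituting this value and $u=1+s(1-\tau)$ gives
$$\frac{\Gamma}{s(1-\tau)}\ge\Big(\frac4{1+\tau}+\tau-1-\frac3{2+\tau}\Big)s^2-2\Big(1-\frac1{(1+\tau)(2+\tau)}\Big)s+\frac{3+\tau}{\tau(2+\tau)}.$$
The first coefficient is at least $2-3/(2+\tau)\ge\tau$. The right side therefore exceeds $\tau s^2-2s+1/\tau\ge0$. ∎

### The symmetrizer (H2)

Take $S=(\varpi(x)/\Omega)\operatorname{diag}(-p'(\tau),1)$, and put $\beta=\varpi'/\varpi$. Direct computation gives
$$\frac\Omega\varpi\,r_\pm\cdot M_0r_\pm=-2\tau ua^2\pm au^2-\frac s2(a^2)_x+\beta a^2(\pm a-s).\tag{7.2}$$

On $x<0$, the choice $\beta=-u^2/a^2$ makes (7.2) equal to $-\Gamma$. The choice $\beta=R_\tau/d$ makes it equal to $-a\kappa/(a\pm s)-\frac s2(a^2)_x$, which is uniformly negative near $-\infty$. Since (7.2) is affine in $\beta$, we may join the two choices by a cutoff, using the second near $-\infty$. Then $\varpi\simeq\Omega$.

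On $x>0$, take $\varpi=\Lambda e^{\eta_Rx}$. There $S_0A_0<0$, so $M_0$ is negative definite for large $\eta_R$. This proves (H2a).

Since $S_+A_+<0$ and $\Lambda$ may be taken large, it suffices to check (H2b) when $w_+=0$. Up to a factor, $A_-w_-=(1,-s)$. Thus $w_-=(2s,-a^2-s^2)/d$, and
$$w_-\cdot\operatorname{diag}(a^2,1)A_-w_-=s(3a^2+s^2)/d>0 .$$

### Inviscid stability (H3)

In Eulerian variables this is due to [SYZ, FRYZ]. We give an energy version of their argument in our variables and weight. The first part of the proof of Lemma 1 does not use (H3). So it suffices to prove exponential decay for solutions of $w_t=\mathcal Aw$ with data in the domain.

Put $E_+=\int_0^\infty w\cdot S_0w\,\Omega\,dx$ and $n_+^2=E_++|w(0^+)|^2$. Then $E_+'\le-cn_+^2$.

The function $\psi=(1-\tau_L)^{-1}\int_{\mathbb R}w_1\,dx$ satisfies $\psi'=m$. For $x<0$ put
$$\varphi=\int_{-\infty}^xw_1\,dx'-\psi\,(\tau-\tau_L),\qquad \varrho=\exp\int_0^x\frac{R_\tau}{d}\,dx'\simeq\Omega,\qquad j=1-\tau_* .$$
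Then $\varphi_x=w_1-\psi\tau'$, $\varphi_t=sw_1+w_2$ and $\varphi(0)=j\psi+O(n_+)$. With $R_*=R(\tau_*)$, the second equation and (2.1) become
$$\varphi_{tt}-2s\varphi_{tx}+2\tau u\varphi_t=\varrho^{-1}(\varrho d\varphi_x)_x,\qquad \Big(d\varphi_x+2s\varphi_t-\frac{R_*}j\varphi\Big)\Big|_{x=0}=O(n_+).$$

Put $\mathcal Q=\int_{-\infty}^0\varrho d\varphi_x^2-R_*\varphi(0)^2/j$. This form controls $\int\varrho\varphi_x^2$. That is clear if $R_*\le0$. If $R_*>0$, then $\varrho=R_*/R$, so $\int(\varrho d)^{-1}=(\tau_L-\tau_*)/R_*$. By the Cauchy–Schwarz inequality,
$$\frac{R_*}j\varphi(0)^2\le\frac{\tau_L-\tau_*}{1-\tau_*}\int\varrho d\varphi_x^2 ,$$
and the ratio is less than $1$. By Hardy's inequality for the exponential weight, $\mathcal Q$ also controls $\int\varrho\varphi^2+\varphi(0)^2$.

Multiply the equation by $\varrho\varphi_t$ and by $\varrho\varphi$. Using $2\tau ud+sR_\tau=\kappa$, we get
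$$\frac12\frac d{dt}\Big(\int\varrho\varphi_t^2+\mathcal Q\Big)=-\int\varrho\frac\kappa d\varphi_t^2-s\varphi_t(0)^2+O(n_+|\varphi_t(0)|),$$
$$\frac d{dt}\int\varrho\varphi\varphi_t\le-\frac12\mathcal Q+C\int\varrho\varphi_t^2+Cn_+^2 .$$
Add the first functional, a small multiple of the second, and a large multiple of $E_+$. The sum is equivalent to $\|w\|^2$ and decays exponentially. This proves (H3).

### The layer (H4)

The layer solves $sb(\bar\tau)\bar\tau_y=\Pi(1)-\Pi(\bar\tau)$ and increases from $\tau_*$ to $1$. The sign conditions hold because $A_0^{II,I}=p'<0$ and $A_*^{II,I}=p'+sb'\bar\tau_y<0$. Condition (E2) is automatic for this scalar ODE. Condition (E3) holds because $(1,a)$ and $(1,-s)$ are independent.

For (E1) we use the effective velocity, as in [VY]; see also [MW]. An eigenfunction $w$ with $\lambda\ne0$ has the $L^2$ antiderivative $(\Phi,\Psi)=\lambda^{-1}(B_*w'-A_*w)$. With $H=\Psi-b\Phi'$,
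$$\lambda\Phi-s\Phi'=H'+(b\Phi')',\qquad\lambda H-sH'=a^2\Phi' .$$
Multiplying by $\bar\Phi$ and $\bar H/a^2$ gives
$$\operatorname{Re}\lambda\int\Big(|\Phi|^2+\frac{|H|^2}{a^2}\Big)+\frac s2\int(a^{-2})_y|H|^2+\int b|\Phi'|^2=0 .$$
Since $(a^{-2})_y>0$, the condition $\operatorname{Re}\lambda\ge0$ forces $w=0$. The known theorem of Section 2 now gives (2.2).

### Viscous profiles (H5)

We use Fenichel's theorem [Fe] in the following form. A compact normally hyperbolic manifold of equilibria of the fast system persists as a slow manifold. The slow manifold, its slow flow, and its fast stable and unstable fibers are $C^r$ in $\varepsilon$ up to $\varepsilon=0$, for any finite $r$. An orbit in a fiber approaches its base orbit at a uniform exponential rate in $y$.

The profile equations are
$$sb(\tau)\tau_y=q-\Pi(\tau),\qquad q_y=\varepsilon R(\tau).$$
The strong stable manifold of $(1,\Pi(1))$ depends smoothly on $\varepsilon$ and contains the layer when $\varepsilon=0$. Let $U_\varepsilon$ be the corresponding orbit, normalized by $\tau(0)=\bar\tau(0)$. It satisfies (H5) on $x\ge0$ and converges to $V$ locally in $y$.

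Near the interval between $\tau_L$ and $\tau_*$ we have $d>0$, so the curve $q=\Pi(\tau)$ is normally attracting in backward time. On $x\le0$, our orbit is therefore a slow orbit plus $O(e^{-\theta|y|})$. By the differential equation, the same bound holds for the $y$-derivatives of the difference.

The slow orbit solves $\tau_x=-R/d+O(\varepsilon)$ and starts at $\tau_*+O(\varepsilon)$. The point $\tau_L$ remains an equilibrium, with exponent $\eta_L+O(\varepsilon)$. Hence the slow orbit minus $\tau_L$, and its $x$-derivatives up to order four, are $O(e^{-3\eta_L|x|/4})$. It converges locally in $C^1$ to the inviscid profile. Dominated convergence gives (H5), and Theorem B is proved. ∎

## 8. Proof of Theorem C

Faye and Rodrigues show that their hypothesis implies the Lax count and the exponential spectral stability of both end states. Put $G_\pm=g'(u_\pm)$. By [FR, Lemma 2.1], $l_j\cdot G_\pm r_j<0$, where $l_j,r_j$ are dual left and right eigenvectors of $A_\pm$.

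On each side take $S=\sum_j\kappa_j\,l_j(u)\otimes l_j(u)$, with $\kappa_j=1$ for outgoing modes and $\kappa_j$ large for incoming ones. Then (H2a) holds. By (E3), relation (2.1) bounds the outgoing components by the incoming ones, so (H2b) holds.

Stability of the end states means that $A_\pm^{-1}(G_\pm-\lambda)$ is hyperbolic for $\operatorname{Re}\lambda\ge0$. The equation $(\lambda-\mathcal A)w=h$ thus reduces to an $n\times n$ linear system, with determinant $\mathfrak d(\lambda)$. The problem in [FR] uses the shock position $\psi$, with $m=\lambda\psi$, so its determinant is $\lambda\,\mathfrak d(\lambda)$. Their hypothesis therefore gives $\mathfrak d\ne0$ on $\operatorname{Re}\lambda\ge0$, which is (H3). The known theorem of Section 2 gives (H4).

It remains to prove (H5). We use the transversality method of [Fe, Sz] for
$$u_y=f(u)-\sigma u-q,\qquad q_y=\varepsilon g(u),\qquad\sigma_y=0\qquad\text{in }\mathbb R^{2n+1}.$$
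Near $u_\pm$ the critical manifold is normally hyperbolic. For each $\sigma$ near $\sigma_0$, the slow flow has the hyperbolic equilibrium $u_\pm$. At $(\varepsilon,\sigma)=(0,\sigma_0)$ its linearization is $A_\pm^{-1}G_\pm$. Letting $\lambda\to+\infty$ in $A_\pm^{-1}(G_\pm-\lambda)$ shows that the slow unstable dimension equals the number of negative eigenvalues of $A_\pm$.

Let $\mathcal W^-_\varepsilon$ be the union of the fast unstable fibers over the slow unstable manifolds of $u_-$, as $\sigma$ varies. Define $\mathcal W_\varepsilon^+$ similarly with the stable objects at $u_+$. Both manifolds have dimension $n+1$ and are $C^r$ in $\varepsilon\ge0$. At $\varepsilon=0$ both contain the layer.

A common tangent vector gives a solution of $Z'=A_*Z-mV-\dot q$, with constants $m,\dot q$. Its limits $Z_-$ and $Z_+$ lie in the slow unstable and stable subspaces respectively, and they satisfy (2.1). Then
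$$w(x)=e^{xA_\pm^{-1}G_\pm}Z_\pm\qquad(\pm x>0)$$
belongs to $\ker\mathcal A=\{0\}$. Hence $Z_\pm=0$, so $m=0$ and $\dot q=0$. By (E2), $Z\in\mathbb RV'$.

The intersection is therefore transversal and persists for small $\varepsilon$, with $\sigma_\varepsilon=\sigma_0+O(\varepsilon)$. On each half-line the resulting orbit is a slow orbit $u_\pm+O(\varepsilon e^{-c|x|})$ plus $O(e^{-\theta|y|})$. The derivative bounds follow as in Section 7. This proves (H5) and Theorem C. ∎
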